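\documentclass[11pt]{amsart}
\usepackage[a4paper, margin=1.4in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\setlist[enumerate,1]{label={\upshape(\arabic*)}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\trind}{trind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}

\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\let\se\subseteq

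\title[Clopen bases and countable-dimensionality]{A clopen base does not make a metric space countable-dimensional}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a classical theorem of Hurewicz, a separable metrizable space that has small transfinite dimension is countable-dimensional. Smirnov proved the same for strongly metrizable spaces, which left open the case of arbitrary metrizable spaces. We show that in this generality the theorem fails at the lowest possible level: there is, in ZFC, a complete metric space that has a base of clopen sets and is strongly infinite-dimensional. More generally, for each completely metrizable space $Y$ we construct a Banach space $E$ and a closed subspace $X$ of $Y\times E$ such that $X$ has a clopen base, yet every neighborhood of $X$ contains the graph of a continuous map $Y\to E$. The space $X$ has the same covering dimension as $Y$, and each essential sequence in $Y$ pulls back to an essential sequence in $X$.
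\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Dimension theory is built on three invariants: the small inductive dimension $\ind$, the large inductive dimension $\Ind$, and the covering dimension $\dim$. On separable metrizable spaces all three agree (see, e.g., \cite{HW41}). Kat\v{e}tov \cite{Kat52} and Morita \cite{Mor54} showed that $\Ind=\dim$ holds for all metrizable spaces, and that most of the classical theory of these two invariants does not depend on separability. How much information $\ind$ retains without separability is less well understood. A detailed account can be found in \cite{Eng95}.

The same issue arises for infinite-dimensional spaces. The definition of $\ind$ extends to ordinal values, giving the small transfinite dimension $\trind$. A theorem going back to Hurewicz \cite{Hur28} (see also \cite[Ch.~IV]{HW41}) states that a separable metrizable space for which $\trind$ is defined is countable-dimensional, that is, a countable union of subspaces of finite covering dimension. In the early 1960s, Smirnov \cite{Smi62a,Smi62b} extended this theorem to strongly metrizable spaces, while its counterpart for the large transfinite dimension holds for all metrizable spaces (see \cite{EP83} and \cite[Sec.~7.1]{Eng95}). This left the question of whether every metrizable space that has $\trind$ is countable-dimensional. To our knowledge, it has not been settled even for spaces with $\ind=0$, that is, for spaces with a clopen base.

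That $\ind$ and $\dim$ can differ at all on metrizable spaces was discovered by Roy \cite{Roy62,Roy68}, who constructed a complete metric space with $\ind=0$ and $\dim=1$. Further examples and simplifications followed (see, e.g., \cite{Kul90,Ost90,Lev00}), but these spaces are again one-dimensional. Larger gaps were obtained by Mr\'owka \cite{Mro97,Mro00} and Kulesza \cite{Kul05} under Mr\'owka's hypothesis $S(\aleph_0)$. This hypothesis contradicts the continuum hypothesis, and its consistency was derived from a large cardinal by Dougherty \cite{Dou97}. The work closest to ours is \cite{Kul01}, where Kulesza associates with each complete separable metric space $Y$ a metrizable space with a clopen base which, consistently, has the same covering dimension as $Y$.

In this paper we answer the above question in the negative, without additional set-theoretic assumptions. We construct a complete metric space with a clopen base which not only fails to be countable-dimensional, but is strongly infinite-dimensional (Example~\ref{ex: main}). This is a special case of Theorem~\ref{thm: main}, by which every completely metrizable space $Y$ is the image of a completely metrizable space $X$ with a clopen base under a continuous map that pulls back essential sequences to essential sequences. Since we also have $\dim X=\dim Y$, the conclusion of Kulesza's theorem holds in ZFC, and without separability of $Y$. We point out that spaces of large finite dimension do not by themselves answer the question, as a topological sum of such spaces is countable-dimensional.

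The space $X$ is obtained by iterating a single operation, which replaces a small open set by many clopen copies of its closure. Each copy is separated from the rest of the space by a gap, but the gaps can be as narrow as we please. The idea of using many clopen pieces that cannot all be separated at once is already present in the spaces of Roy and Mr\'owka. The main difficulty lies in passing to the limit. Given a neighborhood of $X$, we need to select one copy of each replaced set so that the neighborhood bridges all the resulting gaps, and the selection at each stage depends on the selections at all later stages. We resolve this by making the selections locally. An infinite chain of dependencies would then converge to a point of $X$, and near such a point all sufficiently late selections are irrelevant. Thus, the dependency relation is well founded, and the selections can be made by recursion.

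\section{Preliminaries}

We work in ZFC, and all spaces are metrizable. Metrics are denoted by $\rho$, and finite products of metric spaces carry the maximum metric. We write $\dist$ for the distance between points or sets, with the convention that the distance to the empty set is $\infty$. A family of subsets of a space is \emph{discrete} if each point has a neighborhood meeting at most one of its members. The closures of the members of such a family are pairwise disjoint, and every union of these closures is closed.

\begin{definition}
Let $X$ be a space.
\begin{enumerate}
    \item We set $\trind X=-1$ if $X=\varnothing$. For an ordinal $\alpha$, we write $\trind X\le\alpha$ if $X$ has a base of open sets whose boundaries have $\trind<\alpha$. We say that $X$ \emph{has $\trind$} if $\trind X\le\alpha$ for some $\alpha$. Allowing only finite $\alpha$ gives the definition of $\ind X$.
    \item We write $\dim X\le n$ if each finite open cover of $X$ has a finite open refinement such that no point lies in more than $n+1$ of its members.
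    \item $X$ is \emph{countable-dimensional} if $X=\bigcup_{i<\omega}X_i$ with $\dim X_i<\infty$ for each $i$.
\end{enumerate}
\end{definition}

In particular, a nonempty space $X$ has a clopen base iff $\ind X=0$ iff $\trind X=0$.

\begin{definition}
A sequence $(A_i,B_i)_{i<\omega}$ of pairs of disjoint closed subsets of a space $X$ is \emph{inessential} if there are open sets $G_i\supseteq A_i$ and $H_i\supseteq B_i$ such that $G_i\cap H_i=\varnothing$ for each $i$ and $X=\bigcup_{i<\omega}(G_i\cup H_i)$. Otherwise, it is \emph{essential}. We call $X$ \emph{strongly infinite-dimensional} if it has an essential sequence.
\end{definition}

We will use the following classical results.

\begin{theorem}[{see, e.g., \cite[Sec.~4.1 and 6.1]{Eng95}}]\label{thm: classical}
\leavevmode
\begin{enumerate}
    \item The class of metrizable spaces with $\dim\le n$ is closed under subspaces, topological sums, and limits of inverse sequences.
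    \item If a metrizable space is a countable union of closed subspaces with $\dim\le n$, then it has $\dim\le n$.
    \item A countable-dimensional metrizable space is not strongly infinite-dimensional.
    \item The pairs of opposite faces of the Hilbert cube $[0,1]^\omega$ form an essential sequence.
\end{enumerate}
\end{theorem}

For a set $D$, let $c_0(D)$ be the Banach space of functions $u\colon D\to\mathbb R$ vanishing at infinity, with the supremum norm, and let $e_d$ be the unit vector corresponding to $d\in D$. The closed subset
\[
J(D)=\{te_d\mid d\in D \text{ and } 0\le t\le 1\}
\]
of $c_0(D)$ is the \emph{hedgehog} with set of spines $D$. It will be important to compare the size of the members of a cover with the number of discrete families it consists of.

\begin{definition}
An \emph{$(m,\eps)$-cover} of a metric space is an open cover by sets of diameter at most $\eps$ which is the union of $m$ (possibly empty) discrete families.
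\end{definition}

\begin{lemma}\label{lem: covers}
\leavevmode
\begin{enumerate}
    \item The real line and all hedgehogs have a $(2,\eps)$-cover for each $\eps>0$.
    \item If $Z$ has an $(m,\eps)$-cover and $Z'$ has an $(m',\eps)$-cover, then every subspace of $Z\times Z'$ has an $(mm',\eps)$-cover.
    \item Every completely metrizable space $Y$ has a compatible complete metric in which it has a $(2^l,4^{-l})$-cover for each $l<\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $i\in\mathbb Z$, let $I_i$ be the open interval with center $i\eps/2$ and radius $\eps/3$. We cover $\mathbb R$ by the $I_i$. We cover $J(D)$ by the set $\{u\in J(D)\mid \|u\|\in I_0\}$, to which we give the index $i=0$, and the sets $\{u\in J(D)\mid u(d)\in I_i\}$ for $d\in D$ and $i\ge1$. In both cases, distinct sets whose indices have the same parity are at distance at least $\eps/6$.

(2) Take the traces on the subspace of the products of members of the two covers.

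(3) By Kowalsky's theorem, $Y$ embeds in a countable power of a hedgehog (see, e.g., \cite[Thm.~4.4.9]{Eng89}). Its image is a $G_\delta$-set because $Y$ is completely metrizable, and a $G_\delta$-subset of a metrizable space $T$ is homeomorphic to a closed subspace of $T\times\mathbb R^\omega$ (see, e.g., \cite[Sec.~4.3]{Eng89}). We may therefore assume that $Y$ is closed in $\prod_{i<\omega}Y_i$, where each $Y_i$ is a hedgehog or $\mathbb R$. Then
\[
\rho(y,y')=\sup_{i<\omega}\min\{4^{-i},\rho(y_i,y_i')\}
\]
is a compatible complete metric on $Y$. By (1) and (2), $\prod_{i<l}Y_i$ has a $(2^l,4^{-l})$-cover, and its preimage in $Y$ is as required.
\end{proof}

\section{Splitting along discrete families}\label{sec: construction}

In this section, we construct the space $X$ and show that it has a clopen base. We first describe one step of the construction.

\begin{definition}\label{def: splitting}
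Let $Z$ be a metric space, $\V$ a discrete family of nonempty open subsets of $Z$, and $0<\eps\le1$. Set $G=\bigcup\V$, and let $D$ be the set of all continuous functions $d\colon Z\to(0,1]$. For $d\in D$, define a continuous function $h_d\colon Z\to(0,\eps]$ by
\[
h_d(z)=\min\{\eps,\ d(z)+\dist(z,Z\setminus G)\}.
\]
\begin{enumerate}
    \item The \emph{sheet} determined by $V\in\V$ and $d\in D$ is
    \[
    S(V,d)=\{(z,h_d(z)e_d)\mid z\in\overline V\}.
    \]
    \item The \emph{$\eps$-splitting of $Z$ along $\V$} is the subspace
    \[
    Z'=\big((Z\setminus G)\times\{0\}\big)\cup\bigcup\{S(V,d)\mid V\in\V \text{ and } d\in D\}
    \]
    of $Z\times J(D)$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem: splitting}
Let $Z'$ be the $\eps$-splitting of $Z$ along $\V$.
\begin{enumerate}
    \item $Z'$ is closed in $Z\times c_0(D)$.
    \item Each sheet is clopen in $Z'$. If $(z,u)\in Z'$ and $z\in V\in\V$, then $(z,u)\in S(V,d)$ for some $d\in D$.
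    \item $\dim Z'\le\dim Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that a sequence of points $(z_i,u_i)\in Z'$ converges to $(z,u)$. If $u\ne0$, then $u(d)>0$ for some $d\in D$. For all large $i$ we then have $u_i(d)>0$, so $z_i\in\overline G$ and $u_i=h_d(z_i)e_d$. Therefore, $z\in\overline G$ and $u=h_d(z)e_d$, which means that $(z,u)$ lies in a sheet. Now let $u=0$. Since $\|u_i\|\ge\min\{\eps,\dist(z_i,Z\setminus G)\}$ for each $i$, we get $\dist(z,Z\setminus G)=0$. Thus, $z\in Z\setminus G$, and again $(z,u)\in Z'$.

(2) The sheet $S(V,d)$ is closed because it is the graph of a continuous map on a closed set. It is open because it consists of those $(z,u)\in Z'$ for which $u(d)>0$ and $z$ is not in the closure of $G\setminus V$. The second claim holds since $V$ misses both $Z\setminus G$ and the closures of the other members of $\V$.

(3) The set $(Z\setminus G)\times\{0\}$ is closed in $Z'$ and homeomorphic to a subspace of $Z$. Its complement is open, hence an $F_\sigma$-set, and by (2) it is a topological sum of sheets, each homeomorphic to a subspace of $Z$. Now apply Theorem~\ref{thm: classical}(1,2).
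\end{proof}

\begin{example}
Let $Z=[0,1]$, $\V=\{[0,\frac12)\}$, and $\eps=1$. Then $Z'$ consists of the segment $[\frac12,1]\times\{0\}$ and one clopen arc over $[0,\frac12]$ for each $d\in D$. The right endpoint of this arc is at distance $d(\frac12)$ from $(\frac12,0)$. Thus, none of the arcs is attached to the segment, but every neighborhood of $Z'$ in $Z\times c_0(D)$ joins some of them to it.
\end{example}

For the rest of this section and the next, we fix a nonempty completely metrizable space $Y$ with a metric as in Lemma~\ref{lem: covers}(3). Define integers $N_n$ and positive reals $\eps_k$ by
\[
N_0=0,\qquad N_{n+1}=N_n+2^{2N_n+n},\qquad \eps_k=4^{-(N_n+n)}\ \text{ for } N_n\le k<N_{n+1}.
\]
Then $1=\eps_0\ge\eps_1\ge\cdots$ and
\begin{equation}\label{eq: sum}
\sum_{k<\omega}\eps_k=\sum_{n<\omega}2^{-n}<\infty.
\end{equation}

We recursively define spaces
\[
Z_k\se Y\times J(D_0)\times\dots\times J(D_{k-1})
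\]
and discrete families $\V_k$ of nonempty open subsets of $Z_k$, beginning with $Z_0=Y$. Suppose that $Z_{N_n}$ has been defined. By Lemma~\ref{lem: covers}, with $l=N_n+n$, it has a $(2^{2N_n+n},\eps_{N_n})$-cover. We write this cover as the union of discrete families $\U_k$, where $N_n\le k<N_{n+1}$. For each such $k$ in turn, we let
\begin{itemize}
    \item $\V_k$ be the family of nonempty preimages of members of $\U_k$ under the projection $Z_k\to Z_{N_n}$;
    \item $D_k$ be the set of continuous functions $Z_k\to(0,1]$;
    \item $Z_{k+1}\se Z_k\times J(D_k)$ be the $\eps_k$-splitting of $Z_k$ along $\V_k$.
\end{itemize}
For $d\in D_k$, we continue to write $h_d\colon Z_k\to(0,\eps_k]$ for the function used in this splitting.

It is convenient to place all these spaces in one complete metric space. Set
\[
E=c_0\Big(\bigsqcup_{k<\omega}D_k\Big)\qquad\text{and}\qquad P=Y\times E.
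\]
We view $Z_k$ as a subspace of $P$ by giving the value $0$ to the coordinates in $D_j$ for $j\ge k$. Let $p_k\colon P\to P$ be the map that replaces these coordinates by $0$. Let $q_k\colon P\to E$ be the map that keeps these coordinates, replaces those in $D_j$ for $j<k$ by $0$, and forgets the $Y$-coordinate. For $x,x'\in P$, we have
\begin{equation}\label{eq: metric}
\rho(x,x')=\max\{\rho(p_k(x),p_k(x')),\ \|q_k(x)-q_k(x')\|\}.
\end{equation}

\begin{definition}
We set $X=\{x\in P\mid p_k(x)\in Z_k\text{ for all }k<\omega\}$.
\end{definition}

\begin{lemma}\label{lem: tower}
\leavevmode
\begin{enumerate}
    \item Each $Z_k$ is closed in $P$, and $p_k[Z_j]\se Z_k$ for $j\ge k$.
    \item If $x\in X\cup\bigcup_j Z_j$, then for each $k$ all coordinates of $q_k(x)$ lie in $[0,\eps_k]$. In particular, $\rho(x,p_k(x))\le\eps_k$.
    \item Each member of $\V_k$ has diameter at most $\eps_k$.
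    \item For each $x\in X$, there are infinitely many $k$ with $p_k(x)\in\bigcup\V_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) This follows by induction from Definition~\ref{def: splitting} and Lemma~\ref{lem: splitting}(1).

(2) The coordinates of $x$ in $D_i$ lie in $[0,\eps_i]$, and $\eps_i\le\eps_k$ for $i\ge k$.

(3) Let $N_n\le k<N_{n+1}$ and $V\in\V_k$. Then $p_{N_n}[V]$ is contained in a member of $\U_k$, so it has diameter at most $\eps_{N_n}=\eps_k$. By (2), the same bound holds for $q_{N_n}[V]$. Now use \eqref{eq: metric}.

(4) For each $n$, the families $\U_k$ with $N_n\le k<N_{n+1}$ together cover $Z_{N_n}$. Therefore, $p_{N_n}(x)\in\bigcup\U_k$ for one such $k$, and hence $p_k(x)\in\bigcup\V_k$.
\end{proof}

\begin{proposition}\label{prop: clopen base}
The space $X$ is closed in $P$, has a clopen base, and satisfies $\dim X\le\dim Y$.
\end{proposition}

\begin{proof}
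That $X$ is closed follows from Lemma~\ref{lem: tower}(1). Let $x\in X$ and $\delta>0$. By Lemma~\ref{lem: tower}(4), there are $k$ and $V\in\V_k$ such that $\eps_k<\delta$ and $p_k(x)\in V$. By Lemma~\ref{lem: splitting}(2), $p_{k+1}(x)$ lies in a sheet $S(V,d)$, which is clopen in $Z_{k+1}$. Thus,
\[
C=\{x'\in X\mid p_{k+1}(x')\in S(V,d)\}
\]
is a clopen neighborhood of $x$ in $X$. Since $p_k[C]\se\overline V$, Lemma~\ref{lem: tower}(2,3) and \eqref{eq: metric} show that $C$ has diameter at most $\eps_k<\delta$. Consequently, $X$ has a clopen base.

Suppose that $z_k\in Z_k$ and $p_k(z_{k+1})=z_k$ for all $k$. By Lemma~\ref{lem: tower}(2), the sequence $(z_k)$ is Cauchy. Its limit $x$ satisfies $p_k(x)=z_k$ for all $k$, and so $x\in X$. Moreover, $\rho(x,x')\le\max\{\rho(p_k(x),p_k(x')),\eps_k\}$ for all $x,x'\in X$. Therefore, $x\mapsto(p_k(x))_{k<\omega}$ is a homeomorphism of $X$ onto the limit of the inverse sequence $Z_0\leftarrow Z_1\leftarrow\cdots$. By Lemma~\ref{lem: splitting}(3) and Theorem~\ref{thm: classical}(1), $\dim X\le\dim Y$.
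\end{proof}

\section{Selections, gaps, and continuous graphs}\label{sec: graphs}

Throughout this section, $W$ is a fixed open subset of $P$ containing $X$. Our goal is to find a continuous map $Y\to E$ whose graph lies in $W$. We will lift $Y$ to $X$ discontinuously, by selecting one sheet over each set that was split, and then smooth out the jumps inside $W$.

\begin{definition}
\leavevmode
\begin{enumerate}
    \item A \emph{piece} is a pair $(k,V)$ with $k<\omega$ and $V\in\V_k$. We write $\partial V$ for the boundary of $V$ in $Z_k$.
    \item A \emph{selection} is a function $c$ that assigns to each piece $(k,V)$ an element $c(k,V)$ of $D_k$.
\end{enumerate}
\end{definition}

Since $\V_k$ is a discrete family of open sets, $\partial V$ misses $\bigcup\V_k$. Thus, as a subset of $P$, it is contained in both $Z_k$ and $Z_{k+1}$.

A selection $c$ determines maps $\varphi^c_k\colon Z_k\to Z_{k+1}$, given by
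\[
\varphi^c_k(z)=
\begin{cases}
(z,h_d(z)e_d) & \text{if } z\in V\in\V_k \text{ and } d=c(k,V),\\
(z,0) & \text{if } z\notin\bigcup\V_k.
\end{cases}
\]
In the second case, $\varphi^c_k(z)$ and $z$ are the same point of $P$. The \emph{$c$-orbit} of $z\in Z_k$ is the sequence $(z_j)_{j\ge k}$ with $z_k=z$ and $z_{j+1}=\varphi^c_j(z_j)$. We have $p_j(z_{j+1})=z_j$, so the orbit converges to a point $\Phi^c_k(z)\in X$. The maps $\Phi^c_k\colon Z_k\to X$ satisfy
\begin{equation}\label{eq: lifts}
p_{k+1}\circ\Phi^c_k=\varphi^c_k\qquad\text{and}\qquad\Phi^c_k=\Phi^c_{k+1}\circ\varphi^c_k.
\end{equation}

The next definition measures how much room $W$ leaves for averaging the values of $\Phi^c_k$ near a point. As usual, $\conv$ denotes the convex hull in $E$.

\begin{definition}
Let $c$ be a selection, $z\in Z_k$, and $r>0$. We let $K^c_k(z,r)$ be the set of $x\in P$ such that
\[
\rho(p_k(x),z)<r\quad\text{and}\quad q_k(x)\in\conv\{q_k(\Phi^c_k(w))\mid w\in Z_k,\ \rho(w,z)<r\}.
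\]
We then define $r^c_k\colon Z_k\to[0,\eps_k]$ by
\[
r^c_k(z)=\sup\{r\in(0,\eps_k]\mid K^c_k(z,r)\se W\},
\]
where $\sup\varnothing=0$.
\end{definition}

\begin{lemma}\label{lem: radius}
Let $c$ be a selection and $z,z'\in Z_k$.
\begin{enumerate}
    \item If $0<r<r^c_k(z)$, then $K^c_k(z,r)\se W$.
    \item $|r^c_k(z)-r^c_k(z')|\le\rho(z,z')$.
    \item If $\dist(z,P\setminus W)>\eps_k$, then $r^c_k(z)=\eps_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the triangle inequality, $K^c_k(z',r')\se K^c_k(z,r)$ whenever $0<r'\le r-\rho(z,z')$. This gives (1) and (2). For (3), let $x\in K^c_k(z,\eps_k)$. Then $\|q_k(x)\|\le\eps_k$ by Lemma~\ref{lem: tower}(2). Since $p_k(z)=z$ and $q_k(z)=0$, it follows from \eqref{eq: metric} that $\rho(x,z)\le\eps_k$. Thus, $x\in W$.
\end{proof}

We would like $r^c_0$ to be positive everywhere. For this, the gaps along the boundaries of pieces have to be sufficiently narrow.

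\begin{definition}
A selection $c$ \emph{bridges} a piece $(k,V)$ if the function $d=c(k,V)$ satisfies $d(z)<r^c_{k+1}(z)$ for all $z\in\partial V$.
\end{definition}

\begin{lemma}\label{lem: orbit}
Let $c$ be a selection and $(z_j)_{j\ge k}$ the $c$-orbit of $z\in Z_k$. If $c$ bridges each piece $(j,V)$ such that $j\ge k$ and $z_j\in\partial V$, then $r^c_k(z)>0$.
\end{lemma}

\begin{proof}
We omit the superscript $c$. The orbit converges to a point of the open set $W$, so $r_j(z_j)>0$ for all large $j$ by Lemma~\ref{lem: radius}(3). It is therefore enough to show that, for $j\ge k$, from $r_{j+1}(z_{j+1})>0$ it follows that $r_j(z_j)>0$.

Assume that $r_{j+1}(z_{j+1})>0$. We first find $s$ and $r$ with $0<s\le r<r_{j+1}(z_{j+1})$ such that
\begin{equation}\label{eq: jump}
\rho(\varphi_j(w),z_{j+1})<r\quad\text{for all } w\in Z_j \text{ with } \rho(w,z_j)<s.
\end{equation}
There are two cases.
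\begin{itemize}
    \item Suppose $z_j$ is not on the boundary of any member of $\V_j$. Then it lies either in a member of $\V_j$ or outside the closure of $\bigcup\V_j$. Hence, $\varphi_j$ is continuous at $z_j$, and we can take $r=r_{j+1}(z_{j+1})/2$ and any sufficiently small $s$.
    \item Suppose $z_j\in\partial V$ with $V\in\V_j$, and let $d=c(j,V)$. Then $z_{j+1}=z_j$. Because $c$ bridges $(j,V)$, there is $r$ such that
    \[
    h_d(z_j)\le d(z_j)<r<r_{j+1}(z_{j+1}).
    \]
    A point $w\in Z_j$ close enough to $z_j$ lies in no member of $\V_j$ other than $V$, so $\rho(\varphi_j(w),z_{j+1})\le\max\{\rho(w,z_j),h_d(w)\}$. Since $h_d$ is continuous, \eqref{eq: jump} holds for all sufficiently small $s$.
\end{itemize}

We claim that $K_j(z_j,s)\se K_{j+1}(z_{j+1},r)$. Let $x\in K_j(z_j,s)$, and write $q_j(x)$ as a finite convex combination
\[
q_j(x)=\sum_i\lambda_i\,q_j(\Phi_j(w_i)),\quad\text{where } w_i\in Z_j \text{ and } \rho(w_i,z_j)<s.
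\]
By \eqref{eq: lifts}, the restriction of $x$ to the coordinates in $D_j$ is a convex combination of the restrictions of the points $\varphi_j(w_i)$. By \eqref{eq: jump}, it is therefore at distance less than $r$ from the restriction of $z_{j+1}$. Together with $\rho(p_j(x),z_j)<s\le r$, this yields $\rho(p_{j+1}(x),z_{j+1})<r$. Using \eqref{eq: lifts} again,
\[
q_{j+1}(x)=\sum_i\lambda_i\,q_{j+1}\big(\Phi_{j+1}(\varphi_j(w_i))\big),
\]
and each $\varphi_j(w_i)$ is a point of $Z_{j+1}$ at distance less than $r$ from $z_{j+1}$. This proves the claim. By Lemma~\ref{lem: radius}(1), $K_j(z_j,s)\se W$. Since $s\le\eps_{j+1}\le\eps_j$, we conclude that $r_j(z_j)\ge s>0$.
\end{proof}

It remains to produce a selection that bridges all pieces. This cannot be done by recursion on $k$, since $r^c_{k+1}$ depends on the values $c(j,V')$ for $j>k$. We instead use the following relation, which records the values that actually matter.

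\begin{definition}
\leavevmode
\begin{enumerate}
    \item A piece $(k,V)$ is \emph{safe} if $\dist(V,P\setminus W)>\eps_k$.
    \item For pieces $(j,V')$ and $(k,V)$, we write $(j,V')\prec(k,V)$ if $(k,V)$ is not safe, $j>k$, and $\dist(V,V')\le\eps_k$ in $P$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem: local}
Let $(k,V)$ be a piece and $z\in\partial V$.
\begin{enumerate}
    \item If $(k,V)$ is safe, then $r^c_{k+1}(z)=\eps_{k+1}$ for every selection $c$.
    \item If two selections $c$ and $c'$ agree on all pieces $(j,V')\prec(k,V)$, then $r^c_{k+1}(z)=r^{c'}_{k+1}(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $\dist(z,P\setminus W)\ge\dist(V,P\setminus W)>\eps_k\ge\eps_{k+1}$, so Lemma~\ref{lem: radius}(3) applies.

(2) By (1), we may assume that $(k,V)$ is not safe. Let $w\in Z_{k+1}$ with $\rho(w,z)<\eps_{k+1}$, and let $(w_j)_{j\ge k+1}$ be its $c$-orbit. Since $p_{k+1}(w_j)=w$ and $q_{k+1}(z)=0$, Lemma~\ref{lem: tower}(2) and \eqref{eq: metric} give $\rho(w_j,z)\le\eps_{k+1}\le\eps_k$. Thus, if $w_j\in V'\in\V_j$, then $(j,V')\prec(k,V)$, and so $c(j,V')=c'(j,V')$. By induction on $j$, the $c'$-orbit of $w$ is also $(w_j)_{j\ge k+1}$. Therefore, $\Phi^c_{k+1}(w)=\Phi^{c'}_{k+1}(w)$ for all such $w$, and hence $K^c_{k+1}(z,r)=K^{c'}_{k+1}(z,r)$ for all $r\le\eps_{k+1}$.
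\end{proof}

\begin{lemma}\label{lem: well founded}
The relation $\prec$ is well founded.
\end{lemma}

\begin{proof}
Suppose there are pieces $(k_i,V_i)$ with $(k_{i+1},V_{i+1})\prec(k_i,V_i)$ for all $i<\omega$. Then $k_0<k_1<\cdots$, and none of these pieces is safe. Choose $v_i\in V_i$. By Lemma~\ref{lem: tower}(3),
\[
\rho(v_i,v_{i+1})\le\eps_{k_i}+\dist(V_i,V_{i+1})+\eps_{k_{i+1}}\le3\eps_{k_i}.
\]
By \eqref{eq: sum}, the sequence $(v_i)$ is Cauchy, so it has a limit $x\in P$. For each $k$, we have $p_k(v_i)\in Z_k$ as soon as $k_i\ge k$. Since $Z_k$ is closed, $p_k(x)\in Z_k$. Therefore, $x\in X\se W$, and so $\dist(x,P\setminus W)>0$. But then, for all large $i$,
\[
\dist(V_i,P\setminus W)\ge\dist(x,P\setminus W)-\rho(x,v_i)-\eps_{k_i}>\eps_{k_i}.
\]
Thus, $(k_i,V_i)$ is safe, a contradiction.
\end{proof}

\begin{proposition}\label{prop: selection}
There is a selection that bridges every piece.
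\end{proposition}

\begin{proof}
We define $c$ by recursion on $\prec$, which is possible by Lemma~\ref{lem: well founded}. Suppose $c$ has been defined on all pieces $(j,V')\prec(k,V)$. By Lemma~\ref{lem: local}(2), these values determine the restriction $r$ of $r^c_{k+1}$ to $\partial V$, no matter how $c$ is defined elsewhere. By Lemma~\ref{lem: radius}(2), $r$ is continuous. If $r$ has a zero, we let $c(k,V)$ be the constant function $1$. Otherwise, we use the Tietze theorem to extend $r/2$ to a continuous function $g\colon Z_k\to[0,1]$, and let $c(k,V)$ be the function
\[
z\mapsto\min\{1,\ g(z)+\dist(z,\partial V)\}.
\]
It belongs to $D_k$ and agrees with $r/2$ on $\partial V$. Consequently, the resulting selection $c$ bridges each piece $(k,V)$ for which $r^c_{k+1}$ is positive on $\partial V$.

We show by induction on $\prec$ that $c$ bridges every piece $(k,V)$. If $(k,V)$ is safe, then $r^c_{k+1}$ is positive on $\partial V$ by Lemma~\ref{lem: local}(1). Suppose it is not safe. Let $z\in\partial V$, and let $(z_j)_{j\ge k+1}$ be the $c$-orbit of $z$ as a point of $Z_{k+1}$. By Lemma~\ref{lem: tower}(2), $\rho(z_j,z)\le\eps_{k+1}\le\eps_k$. Therefore, each piece $(j,V')$ with $j\ge k+1$ and $z_j\in\partial V'$ satisfies $(j,V')\prec(k,V)$, and so is bridged by the inductive hypothesis. By Lemma~\ref{lem: orbit}, $r^c_{k+1}(z)>0$. Thus, in either case, $c$ bridges $(k,V)$.
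\end{proof}

The last step is the usual partition of unity argument for approximating set-valued maps with convex values (cf.~\cite{Cel69}).

\begin{theorem}\label{thm: graph}
For every open $W\se Y\times E$ with $X\se W$, there is a continuous map $f\colon Y\to E$ such that $(y,f(y))\in W$ for all $y\in Y$.
\end{theorem}

\begin{proof}
Let $c$ be given by Proposition~\ref{prop: selection}, and set $r=r^c_0$. By Lemma~\ref{lem: orbit}, $r$ is positive on $Z_0=Y$. Since $Y$ is paracompact, there are a locally finite partition of unity $(\lambda_i)_{i\in I}$ on $Y$ and points $y_i\in Y$ such that $\lambda_i(y)>0$ implies $\rho(y,y_i)<r(y_i)/4$. Define a continuous map $f\colon Y\to E$ by
\[
f(y)=\sum_{i\in I}\lambda_i(y)\,q_0(\Phi^c_0(y_i)).
\]
If $\lambda_i(y)>0$, then $4\rho(y,y_i)<r(y_i)\le r(y)+\rho(y,y_i)$ by Lemma~\ref{lem: radius}(2), so $\rho(y,y_i)<r(y)/3$. Thus, $(y,f(y))\in K^c_0(y,r(y)/3)$, and this set is contained in $W$ by Lemma~\ref{lem: radius}(1).
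\end{proof}

\section{Strongly infinite-dimensional spaces with a clopen base}

We now use Theorem~\ref{thm: graph} to transfer open covers from $X$ to $Y$, from which our main results will follow. We keep the notation of Section~\ref{sec: construction}, and write $\pi\colon X\to Y$ for the projection. It is onto since $\pi\circ\Phi^c_0$ is the identity for every selection $c$.

\begin{lemma}\label{lem: transfer}
Let $(G_i)_{i\in I}$ be an open cover of $X$, and let $U_i\se Y$ be open sets with $\pi[G_i]\se U_i$. Then there is an open cover $(O_i)_{i\in I}$ of $Y$ such that $O_i\se U_i$ for each $i$ and, for each nonempty finite $F\se I$,
\[
\bigcap_{i\in F}G_i=\varnothing\quad\Longrightarrow\quad\bigcap_{i\in F}O_i=\varnothing.
\]
\end{lemma}

\begin{proof}
We use Kuratowski's method of extending open sets from a subspace of a metric space. Set
\[
W_i=\{x\in U_i\times E\mid\dist(x,X)<\dist(x,X\setminus G_i)\}.
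\]
Then $W_i$ is open in $P$ and contains $G_i$. If $F$ is finite and $\bigcap_{i\in F}G_i=\varnothing$, then $\dist(x,X)=\min_{i\in F}\dist(x,X\setminus G_i)$ for all $x\in P$, and hence $\bigcap_{i\in F}W_i=\varnothing$. By Theorem~\ref{thm: graph}, $\bigcup_{i\in I}W_i$ contains the graph of a continuous map $f\colon Y\to E$. The sets $O_i=\{y\in Y\mid(y,f(y))\in W_i\}$ are as required.
\end{proof}

\begin{theorem}\label{thm: main}
For every nonempty completely metrizable space $Y$, there are a completely metrizable space $X$ and a continuous surjection $\pi\colon X\to Y$ such that
\begin{enumerate}
    \item $\ind X=0$;
    \item if $(A_i,B_i)_{i<\omega}$ is essential in $Y$, then $(\pi^{-1}[A_i],\pi^{-1}[B_i])_{i<\omega}$ is essential in $X$;
    \item $\dim X=\dim Y$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $X$ and $\pi$ be as above. By Proposition~\ref{prop: clopen base}, $X$ is a closed subspace of the complete metric space $P$, and (1) holds.

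(2) Suppose that $(\pi^{-1}[A_i],\pi^{-1}[B_i])_{i<\omega}$ is inessential, as witnessed by open sets $G_i,H_i\se X$. Then $\pi[G_i]\se Y\setminus B_i$ and $\pi[H_i]\se Y\setminus A_i$. By Lemma~\ref{lem: transfer}, there are open sets $O_i\se Y\setminus B_i$ and $O_i'\se Y\setminus A_i$ such that $O_i\cap O_i'=\varnothing$ for each $i$ and $Y=\bigcup_i(O_i\cup O_i')$. Since $Y$ is paracompact, this cover has a closed shrinking, so there are closed sets $C_i\se O_i$ and $C_i'\se O_i'$ with $Y=\bigcup_i(C_i\cup C_i')$. The closed sets $A_i\cup C_i$ and $B_i\cup C_i'$ are disjoint, and hence have disjoint open neighborhoods. These witness that $(A_i,B_i)_{i<\omega}$ is inessential.

(3) By Proposition~\ref{prop: clopen base}, $\dim X\le\dim Y$. Conversely, suppose that $\dim X\le n$, and let $\U$ be a finite open cover of $Y$. The preimage of $\U$ has a finite open refinement $(G_i)_{i\in I}$ in which any $n+2$ members with distinct indices have empty intersection. Choose $U_i\in\U$ with $\pi[G_i]\se U_i$. Then Lemma~\ref{lem: transfer} provides a finite open refinement of $\U$ with the same property. Thus, $\dim Y\le n$.
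\end{proof}

Applying the theorem to the Hilbert cube produces the space promised in the title.

\begin{example}\label{ex: main}
Let $Y=[0,1]^\omega$, and let $\pi\colon X\to Y$ be given by Theorem~\ref{thm: main}. Then $X$ is completely metrizable and $\ind X=0$. By Theorems~\ref{thm: classical}(4) and~\ref{thm: main}(2), the preimages of the pairs of opposite faces of $Y$ form an essential sequence in $X$. Therefore, $X$ is strongly infinite-dimensional, and so by Theorem~\ref{thm: classical}(3) it is not countable-dimensional.
\end{example}

\begin{remark}
Let $X$ be the space of Example~\ref{ex: main}.
\begin{enumerate}
    \item The power $X^\omega$ is also completely metrizable and has a clopen base. Each of its nonempty open subspaces contains a closed copy of $X$, and an essential sequence in a closed subspace is essential in the whole space. Thus, every nonempty open subspace of $X^\omega$ is strongly infinite-dimensional.
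    \item We have $|Z_0|=2^{\aleph_0}$ and $|Z_{k+1}|\le2^{|Z_k|}$, so the weight of $X$ is at most $\beth_\omega$. We have made no attempt to minimize it. It cannot be countable since $\ind=\dim$ for separable metrizable spaces.
\end{enumerate}
\end{remark}

As a byproduct, we see that $\ind\le\dim$ is the only relation between the values of these invariants on complete metric spaces.

\begin{corollary}\label{cor: pairs}
For all $0\le m\le n\le\infty$, there is a completely metrizable space with $\ind=m$ and $\dim=n$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm: main} to $[0,1]^n$, and take the topological sum of the resulting space with $[0,1]^m$. Here $[0,1]^\infty$ stands for the Hilbert cube.
\end{proof}

We close with the question from which we started. The space of Example~\ref{ex: main} has $\trind=0$ and is not countable-dimensional. Hence, the theorem of Hurewicz and Smirnov does not extend to all metrizable spaces. Moreover, it cannot be recovered by assuming completeness, by bounding the value of $\trind$, or by weakening its conclusion to the statement that the space is not strongly infinite-dimensional.

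\end{document}
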